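\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sB}{\mathsf B}

\title{A spectral theorem for commuting transformations\\ and the completeness of Bohr obstructions}
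\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a spectral theorem for multiple correlations. If $T_1,\dots,T_k$ are arbitrary commuting measure-preserving transformations and $f_0,\dots,f_k$ are bounded real functions, then $\int f_0\cdot T_1^{a_1}f_1\cdots T_k^{a_k}f_k\,d\mu$ lies, at every $a\in\Z^k$, between two Fourier transforms of measures whose means are as close as we please.

Consequently, Weyl's criterion alone implies a multidimensional Szemer\'edi theorem. For every Weyl-equidistributed tuple of integer sequences $u_1,\dots,u_k$, every dense subset of $\Z^k$ contains corners $x,x+u_1(n)e_1,\dots,x+u_k(n)e_k$, and the associated ergodic averages converge to the product of conditional expectations. This removes the seminorm hypothesis from a theorem of Frantzikinakis and Kuca. More generally, for tuples that do not concentrate on small Bohr sets, Bohr sets are the only obstructions to multiple recurrence for a positive proportion of times. The results apply to arbitrary roundings and to Hardy-field sequences of superpolynomial growth.
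\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.} Primary 37A44; Secondary 37A30, 11B30.

\noindent\textbf{Keywords.} Multiple recurrence, commuting transformations, Bohr sets, Hardy-field sequences, multiple correlation sequences.

\section{Introduction and main results}

\subsection{Background and the criterion of Frantzikinakis--Kuca}

Given sequences $u_1,\dots,u_k:\N\to\Z$ and vectors $v_1,\dots,v_k\in\Z^d$, one would like to know whether every subset of $\Z^d$ of positive upper Banach density contains a configuration
\begin{equation}\label{eq:pattern}
x,\quad x+u_1(n)v_1,\quad\dots,\quad x+u_k(n)v_k .
\end{equation}
For $d=1$ and rounded Hardy-field functions of polynomial growth, Bergelson, Moreira and Richter \cite{BMR} gave broad sufficient conditions. Ouyang, Rodr\'iguez-Mart\'in, Xu and Zhang \cite{ORXZ} showed that natural weakenings of those conditions fail. Their counterexamples are \emph{basic Bohr sets} $E=\{n\in\N:\|n\theta_j\|_\T<\varepsilon,\ 1\le j\le r\}$. For these, already the single return-time sets
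\[
R_{u_i}(E)=\{n\in\N: u_i(n)\in E-E\}
\]
have a small intersection. This raises a converse question.

\begin{question}\label{q1}
When are Bohr sets the only obstructions to the configurations \eqref{eq:pattern}?
\end{question}

For $k=1$ the standard tool is the theorem of Herglotz, by which $\int f_0\cdot T^af_1\,d\mu$ is the Fourier transform of a measure. It turns averages along any sequence into exponential sums. To find a substitute for
\begin{equation}\label{eq:corr}
c(a)=\int f_0\cdot T_1^{a_1}f_1\cdots T_k^{a_k}f_k\,d\mu,\qquad a\in\Z^k,
\end{equation}
is the first problem in Frantzikinakis's list \cite{Fr16}. Here and below, $T_1,\dots,T_k$ are commuting invertible measure-preserving transformations of a probability space, and the $f_i$ are bounded. Decompositions of correlation sequences into a structured part and an error that is small in density are known; see \cite{BHK,Fr15,Leng,AH}. Such an error may be large on the whole range of a sparse sequence. Bri\"et and Green \cite{BG} showed that uniform approximation by integral combinations of nilsequences can fail.

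For sparse sequences one has instead the following criterion, which extends \cite{Fr23}. Write $e(t)=e^{2\pi it}$, and let $\cI(T)$ be the $\sigma$-algebra of $T$-invariant sets.

\begin{theorem}[Frantzikinakis--Kuca {\cite[Theorem 2.1]{FK}}]\label{thm:FK}
The averages $\frac1N\sum_{n\le N}\prod_iT_i^{u_i(n)}f_i$ converge in $L^2$ to $\prod_iE(f_i\mid\cI(T_i))$ in every system if and only if both of the following hold.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\frac1N\sum_{n\le N}e(t\cdot u(n))\to0$ for all $t\in\T^k\setminus\{0\}$.
\item The sequences are good for seminorm control in the sense of \cite[Section 2.1]{FK}.
\end{enumerate}
\end{theorem}

Condition (ii) asks that the averages be controlled by Host--Kra seminorms in every system, and it is the hard one to check. For Hardy sequences of polynomial growth, such estimates were obtained by Tsinas \cite{Ts} for one transformation and by Donoso, Koutsogiannis, Kuca, Sun and Tsinas \cite{DKKST} for commuting ones. These proofs use repeated differencing, which terminates only because the growth is polynomial.

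\begin{question}\label{q2}
Does \textup{(i)} imply \textup{(ii)}?
\end{question}

\subsection{Main results}

Let $\cF$ be the algebra of Fourier transforms $\varphi=\widehat\sigma:\Z^k\to\mathbb C$ of complex measures on $\T^k$. Such a function has a mean, $M(\varphi)=\sigma(\{0\})$. We also write $M$ for the mean of a (Bohr) almost periodic function. Call a bounded function $w\ge0$ on $\Z^k$ \emph{negligible} if for every $\varepsilon>0$ there is a real $\varphi\in\cF$ with $w\le\varphi$ everywhere and $M(\varphi)<\varepsilon$.

Let $c_{\rm ap}$ be defined as in \eqref{eq:corr}, with each $f_i$, $i\ge1$, replaced by its projection onto the closed span of the eigenfunctions of $T_i$. It is an almost periodic function.

\begin{mainthm}[Spectral theorem]\label{thm:A}
For all commuting $T_1,\dots,T_k$ and bounded $f_0,\dots,f_k$, the function $|c-c_{\rm ap}|$ is negligible. In particular, if the $f_i$ are real, then for every $\varepsilon>0$ there are real $\varphi_-,\varphi_+\in\cF$ with
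\[
\varphi_-(a)\le c(a)\le\varphi_+(a)\quad\text{for all }a\in\Z^k,\qquad M(\varphi_+-\varphi_-)<\varepsilon .
\]
\end{mainthm}

No ergodicity is assumed. This is essential for combinatorial applications, because the correspondence principle gives no control over the ergodicity of the individual $T_i$.

Let $(\nu_N)$ be probability measures on $\Z^k$. We call $(\nu_N)$ \emph{Weyl-equidistributed} if $\int e(t\cdot a)\,d\nu_N(a)\to0$ for all $t\in\T^k\setminus\{0\}$. We call it \emph{Bohr-diffuse} if for every $\varepsilon>0$ there is $\delta>0$ such that
\[
\limsup_{N\to\infty}\int\varphi\,d\nu_N\le\varepsilon
\quad\text{for every almost periodic }\varphi:\Z^k\to[0,1]\text{ with }M(\varphi)\le\delta .
\]
The first property implies the second. We apply both terms to a sequence $u:\N\to\Z^k$ by taking $\nu_N=\frac1N\sum_{n\le N}\delta_{u(n)}$.

\begin{mainthm}[Positive answer to Question \ref{q2}]\label{thm:B}
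If $(\nu_N)$ is Weyl-equidistributed, then for all commuting $T_1,\dots,T_k$ and bounded $f_1,\dots,f_k$,
\[
\int T_1^{a_1}f_1\cdots T_k^{a_k}f_k\,d\nu_N(a)\longrightarrow\prod_{i=1}^kE(f_i\mid\cI(T_i))\quad\text{in }L^2 .
\]
\end{mainthm}

Our answer to Question \ref{q1} also covers tuples for which Bohr obstructions do occur.

\begin{mainthm}[Completeness of Bohr obstructions]\label{thm:C}
If $u=(u_1,\dots,u_k):\N\to\Z^k$ is Bohr-diffuse, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item For every basic Bohr set $E$, the set $\bigcap_iR_{u_i}(E)$ has positive upper density.
\item For every $E\subset\Z^d$ of positive upper Banach density and all $v_1,\dots,v_k\in\Z^d$, the set of $n$ for which $E$ contains a configuration \eqref{eq:pattern} has positive upper density.
\item For all commuting $T_1,\dots,T_k$, every measurable $A$ and every $\varepsilon>0$, the set of $n$ with
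\[
\mu\bigl(A\cap T_1^{-u_1(n)}A\cap\dots\cap T_k^{-u_k(n)}A\bigr)>\mu(A)^{k+1}-\varepsilon
\]
has positive upper density.
\end{enumerate}
\end{mainthm}

As in \cite{ORXZ}, a \emph{rounding map} is any $\rho:\R\to\Z$ with $\rho(x)-x$ bounded, and $[x]=\lfloor x+\frac12\rfloor$.

\begin{corollary}\label{cor:round}
Let $f_1,\dots,f_k:\N\to\R$ satisfy $\frac1N\sum_{n\le N}e(\sum_is_if_i(n))\to0$ for all sufficiently small $s\in\R^k\setminus\{0\}$. Then $(\rho\circ f_1,\dots,\rho\circ f_k)$ is Bohr-diffuse for every rounding map $\rho$, so Theorem \ref{thm:C} applies to it.
\end{corollary}

\begin{remark}
Theorem \ref{thm:C} needs some hypothesis on $u$ even for $k=1$: list, with long repetitions, K\v r\'i\v z's set of topological but not measurable recurrence \cite{Kriz}. Dependent tuples such as $(u,2u)$ are not Bohr-diffuse. Neither is $(n,n^2)$, so our theorems do not contain the polynomial results of \cite{FK}.
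\end{remark}

The first example shows that the constant in the obstruction \cite[Theorem C]{ORXZ} is exact for one of the families studied there.

\begin{example}[A sharp threshold]\label{ex:1}
Let $g_1(t)=t^{3/2}$ and $g_2(t)=\lambda t^{3/2}+Q(t+\xi)$, where $\lambda\notin\Q$, $Q\in\N$ and $\xi\in\R$. If $Q\|\xi\|_\T>(1+|\lambda|)/2$, then by \cite{ORXZ} some basic Bohr set has $R_{[g_1]}(E)\cap R_{[g_2]}(E)=\varnothing$. If $Q\|\xi\|_\T<(1+|\lambda|)/2$, then $([g_1],[g_2])$ has properties \textup{(i)--(iii)} of Theorem \ref{thm:C}.
\end{example}

The second goes beyond the polynomial growth assumed in \cite{BMR,DKKST}.

\begin{example}[Thick returns at superpolynomial growth]\label{ex:2}
Let $f_i(t)=\exp((\log t)^{\gamma_i})$, with distinct $\gamma_1,\dots,\gamma_k\in(1,4/3)$. For every $\ell\in\N$ and all $v_1,\dots,v_k\in\Z^d$, every subset of $\Z^d$ of positive upper Banach density contains a configuration
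\[
\{x\}\cup\{x+[f_i(n+j)]\,v_i:1\le i\le k,\ 0\le j\le\ell\}.
\]
\end{example}

The proof of Theorem \ref{thm:A} shows that a minimal failure of relative multiple mixing must be algebraic, as in Ledrappier's example \cite{Led}. It is governed by a commutative ring, and the finite quotients of that ring supply the Fourier transforms. We use Austin's method of sated extensions \cite{Aus}. Square arrays over sated extensions with distal parameters appear in \cite{OA2}, a companion to the solution of Rokhlin's multiple mixing problem \cite{OA1}; no result of those papers is used here. Lemma \ref{lem:char} is a measurable form of the Toyoda--Bruck argument for medial quasigroups, and our treatment of cocycles is in the spirit of Moore and Schmidt \cite{MS}. The induction on the number of non-eigenfunctions in Proposition \ref{prop:mean} follows \cite{FK}.

\section{Preliminaries}

\subsection{Negligible functions}

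An \emph{ergodic mean} on $\Z^k$ is a positive linear functional $\E$ on $\ell^\infty(\Z^k)$ that agrees with $M$ on $\cF$. By the spectral theorem, $\E_a\langle U^af,g\rangle=\langle\Pi f,g\rangle$ for every unitary representation $U$, where $\Pi$ projects onto the invariant vectors.

\begin{lemma}\label{lem:negl}
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item A bounded $w\ge0$ is negligible if and only if $\E w=0$ for every ergodic mean $\E$.
\item If $w_y:\Z^k\to[0,1]$ is measurable in $y$ and negligible for almost every $y$ in a standard probability space, then $\int w_y\,dy$ is negligible.
\item If $w$ is negligible and $(\nu_N)$ is Bohr-diffuse, then $\int w\,d\nu_N\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply the Hahn--Banach theorem to the sublinear functional $w\mapsto\inf\{M(\varphi):\varphi\in\cF,\ \varphi\ge w\}$.

(b) By von Neumann's selection theorem, choose measures $\sigma_y$ measurably with $\widehat\sigma_y\ge w_y$ and $\sigma_y(\{0\})<\varepsilon$. Off a set of measure less than $\varepsilon$ their norms are bounded. On that set use the majorant $1$, and integrate.

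(c) First, $\int|\widehat\nu_N|\,d\sigma\to0$ for every continuous probability measure $\sigma$ on $\T^k$. Otherwise, sampling $t_1,\dots,t_L$ from $\sigma$ and using Fatou's lemma gives distinct $t_l$ with $\limsup_N\frac1L\sum_l|\widehat\nu_N(t_l)|\ge\eta$, where $\eta>0$ does not depend on $L$. For suitable unimodular $z_l$, the function $\psi(a)=|\frac1L\sum_lz_le(t_l\cdot a)|$ then has $\limsup\int\psi\,d\nu_N\ge\eta$ and $M(\psi)\le L^{-1/2}$. This is impossible for large $L$.

Now let $w\le1$ and $w\le\varphi\in\cF$. Write $\varphi=\varphi_1+\varphi_2$ according to the atomic and continuous parts of the measure. Then $\varphi_1$ is almost periodic, and $\varphi_1\ge0$ because $\varphi_2\to0$ in density. Also $|\varphi_2|^2$ is the transform of a continuous measure, so $\int|\varphi_2|\,d\nu_N\to0$. The claim follows from $w\le\min(1,\varphi_1)+|\varphi_2|$.
\end{proof}

\subsection{Weakly mixing and distal extensions}

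A \emph{system} is a probability space with a measure-preserving $\Z^m$-action $T^g$, generated by $T_1,\dots,T_m$. Factors are identified with invariant $\sigma$-algebras. We use the following parts of Furstenberg--Zimmer theory \cite{Fu,Jam}, which require neither ergodicity nor separability.

\begin{enumerate}[label=(F\arabic*)]
\item For a factor $C$ of $Y$, the maximal $T_i$-compact extension of $C$ in $Y$ is a factor. A bounded $f$ is orthogonal to it if and only if $\|E(T_i^hf\cdot\bar f\mid C)\|_2\to0$ in density.
\end{enumerate}
We call $Y\to C$ \emph{weakly mixing} if these extensions are trivial for \emph{every} $i$. Equivalently, for each $i$, all $T_i$-invariant functions on $Y\times_CY$ are $C$-measurable. Iterating maximal compact extensions transfinitely, for all $i$, produces the \emph{distal closure} of $C$ in $Y$. It is monotone in $C$ and $Y$, and $Y$ is weakly mixing over it.
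\begin{enumerate}[label=(F\arabic*),start=2]
\item Weak mixing is preserved by base change, relative products, composition, subextensions and inverse limits. If $X\to B$ is weakly mixing and $X$ is independent of $C\supset B$ over $B$, then $X$ is also independent over $B$ of the distal closure of $C$.
\item The maximal $T_i$-compact extension $\cZ(T_i)$ of $\cI(T_i)$ is spanned by bounded functions $f$ with $T_if=e(\theta)f$, where $\theta$ is a $T_i$-invariant function \cite[Theorem 5.2]{FH}. The projection onto $\cZ(T_i)$ preserves every factor.
\end{enumerate}

\subsection{Limit systems}

Fix an ergodic mean $\E$ on $\Z^m\times\Z^p$, with variable $n=(a,d)$. For a system $X$, let $X^\sharp$ be the system generated by the bounded families $F=(F_n)$ in $L^\infty(X)$. Its integral is $\E_n\int F_n\,d\mu$, and $\Z^m$ acts on each $F_n$. It contains $X$ as the constant families, and further copies $J_iX$ of $X$ given by $J_if=(T_i^{a_i}f)_n$. For a factor $B$ we have $E(F\mid B^\sharp)=(E(F_n\mid B))_n$.

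A \emph{pair} $(X,B)$ is a weakly mixing extension $X\to B$ of standard systems, together with a countable invariant group of measurable maps $\alpha:X\to\T^p$, called \emph{twists}. Twists will account for the non-constant eigenvalues in (F3). A pair $(Y,C)$ \emph{extends} $(X,B)$ if $X\subset Y$, $B\subset C$, $X$ is independent of $C$ over $B$, and all twists of $X$ are twists of $Y$.

Let $B^\flat$ be the distal closure of $B^\sharp$ in $X^\sharp$. The \emph{slots} of the pair are the following factors of $X^\sharp$. For $1\le i\le m$, put $X_i=B^\flat\vee J_iX$. Let $X_0$ be the distal closure of the factor generated by $B^\sharp$, by $X$, and by the families $(e(d\cdot\alpha))_n$ with $\alpha$ a twist. Put $X_I=B^\flat\vee\bigvee_{i\in I}X_i$. All these factors grow under extension of the pair.

By (F2), $J_iX$ is independent of $B^\flat$ over $J_iB$. Again by (F2), the slots indexed by $I$ are independent over $B^\flat$ if and only if
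\begin{equation}\label{eq:indep}
\E_{(a,d)}\Bigl\|E\Bigl(f_0\,e(d\cdot\alpha)\prod_{i\in I'}T_i^{a_i}f_i\Bigm|B\Bigr)\Bigr\|_2^2=0
\end{equation}
whenever $\varnothing\ne I'\subset I\setminus\{0\}$ and $E(f_i\mid B)=0$ for $i\in I'$. The factor $f_0e(d\cdot\alpha)$ is omitted if $0\notin I$. We then say simply that these slots are \emph{independent}.

If $(Y,C)$ extends $(X,B)$, then
\begin{equation}\label{eq:base}
E(F\mid J_iY)=E(F\mid J_iB)\qquad\text{for }F\in L^2(B^\flat).
\end{equation}
Indeed, the projection of $(F_n)\in L^2(X^\sharp)$ to $J_iY$ corresponds to the weak mean $\E_nT_i^{-a_i}F_n$, which is $X$-measurable.

\section{Proof of the main results}

\subsection{Relative multiple mixing}

\begin{proposition}\label{prop:mix}
For every ergodic mean and every pair, the slots $X_0,\dots,X_m$ are independent.
\end{proposition}

We deduce this from the following inductive step, which is proved in Sections \ref{sec:array}--\ref{sec:finite}.

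\begin{proposition}\label{prop:step}
Fix an ergodic mean, and let $S$ be $\{1,\dots,m\}$ or $\{0,\dots,m\}$, with $s=|S|\ge3$. Suppose that for every pair, any $s-1$ of the slots indexed by $S$ are independent. Then for every pair all $s$ of them are independent.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:mix}]
The squared norm in \eqref{eq:indep} is an integral over $X\times_BX$ involving $F_i=f_i\otimes\bar f_i$. By weak mixing, $E(F_i\mid\cI(T_i))=0$ for $i\in I'$. Hence any two slots with nonzero indices are independent. By Proposition \ref{prop:step} and induction on $m$, so are $X_1,\dots,X_m$. A second induction gives the full statement once it is known for $m=1$.

For $m=1$ there are only two slots, so we create a third. Define an ergodic mean on $\Z^2\times\Z^p$ by
\[
\E'w=\E_{(a_1,d_1)}\E_{(a_2,d_2)}\,w(a_1,a_2,d_1-d_2).
\]
Take any pair with $m=2$, and put $\Delta\alpha(x,x')=\alpha(x)-\alpha(x')$. For $i=1,2$ we have
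\[
\E'\int F_0\,e(d\cdot\Delta\alpha)\,T_i^{a_i}F_i=\int1_{\{\Delta\alpha=0\}}F_0\,E(F_i\mid\cI(T_i))=0 .
\]
For $i=1$, the inner mean produces the indicator. For $i=2$, the inner mean is $\int e(d_1\cdot\Delta\alpha)H$, where $H$ is the weak mean of $F_0e(-d_2\cdot\Delta\alpha)T_2^{a_2}F_2$, and the outer mean produces the indicator. Thus the three slots for $\E'$ are pairwise independent. By Proposition \ref{prop:step} they are independent.

Return to $m=1$, with $E(f_1\mid B)=0$. Let $w_n$ be the complex conjugate of $E(f_0e(d\cdot\alpha)T_1^af_1\mid B)$, and let $G$ be the weak mean of $w_ne(d\cdot\alpha)T_1^af_1$. The left side of \eqref{eq:indep} equals $\int f_0G$. Taking $T_2=T_1$ above gives
\[
\|G\|_2^2\le\sup_n\|w_n\|_\infty^2\;\E'\bigl\|E\bigl(e(d\cdot\alpha)\,T_1^{a_1}f_1\,T_1^{a_2}\bar f_1\mid B\bigr)\bigr\|_1=0 .\qedhere
\]
\end{proof}

\subsection{Sated pairs and square arrays}\label{sec:array}

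Assume the hypothesis of Proposition \ref{prop:step}. Call the indices $1,\dots,m$ \emph{regular}; there are at least two of them. If $0\notin S$, everything indexed by $0$ is to be ignored.

Consider countably generated factors $\sB\subset B^\flat$ and $Z_0\subset X_0$, where $\sB$ contains every $J_iB$, and $Z_0$ contains $\sB$, $X$ and the families $(e(d\cdot\alpha))_n$. Put $Z_i=\sB\vee J_iX$ for regular $i$, and $Z_I=\sB\vee\bigvee_{i\in I}Z_i$. The pair is \emph{sated} if $\sB$ and $Z_0$ can be chosen so that, for every extension $(Y,C)$,
\begin{equation}\label{eq:sated}
E(F\mid Y_I)\in L^2(Z_I)\qquad\text{for all }F\in L^2(Z_S),\ I\subset S .
\end{equation}

\begin{lemma}\label{lem:sated}
Every pair has a sated extension.
\end{lemma}

\begin{proof}
We build a tower of pairs, with increasing choices of $\sB$ and $Z_0$. At stage $t$ we treat one couple $(F,I)$. Pass to an extension for which $\|E(F\mid Y_I)\|_2$ is within $1/t$ of its supremum over all extensions. Then enlarge $\sB$ and $Z_0$ so that this projection is $Z_I$-measurable. Arrange that every $I$, and every $F$ in a countable dense subset of $L^2(Z_S)$ at every stage, is treated infinitely often. In the inverse limit, $\|E(F\mid Y_I)\|_2\le\|E(F\mid Z_I)\|_2$ for every further extension, which is \eqref{eq:sated}.
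\end{proof}

A failure of independence persists under extension, so we fix a sated pair $(X,B)$. A point $\beta\in\sB$ determines points $b_1,\dots,b_m\in B$. The fibre of $Z_S$ over $\beta$ is a coupling $\lambda_\beta$ of variables $(z_i)_{i\in S}$, where $z_i$ ranges over the fibre $X_{b_i}$ for regular $i$. Any $s-1$ of the $z_i$ are independent. We must show that $\lambda_\beta$ is almost surely a product.

We now apply $\sharp$ a second time. By \eqref{eq:sated} with $I=\varnothing$ and $I=\{0\}$, the system $Z_S$ is weakly mixing over $\sB$ and over $Z_0$. Let $(H_0,C)$ be a sated extension of $(Z_0,\sB)$, and put $Y=Z_S\times_{Z_0}H_0$. If $0\notin S$, put $(Y,C)=(Z_S,\sB)$. For regular $j$ put $H_j=J_jX$. With the twists generated by those of the $H_j$, the pair $(Y,C)$ extends each of the sated pairs $H_j$, $j\in S$. Any $s-1$ of the $H_j$ are independent over $C$.

Each $H_j$ has its own coupling, realized in $H_j^\sharp\subset Y^\sharp$. Denote its variables by $(z_{ji})_{i\in S}$ and its parameter by $\beta_j'$. Conditioning on $C^\flat$, we obtain a square array $(z_{ji})_{j,i\in S}$.

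A regular row $j$ has law $\lambda_{\beta_j'}$. A regular column $i$ lies in $J_iY$ and has law $\lambda_{\beta_i}$, with $\beta_i\in J_i\sB$, except that its $0$-th variable has been enlarged. The enlargement is conditionally independent of the other variables given the original $0$-th variable, so it gives no new information about them. For regular $i,j$, the points $\beta_i$ and $\beta_j'$ determine the same base point for the cell $(j,i)$. By \eqref{eq:base} they are conditionally independent given that point.

\begin{lemma}\label{lem:array}
Almost surely, any $s-1$ columns are independent. Moreover, if $F_j$ is a bounded function of row $j$ for each $j$ in a proper subset of $S$, then for every $I\subset S$,
\begin{equation}\label{eq:rows}
E\Bigl(\prod_jF_j\Bigm|\text{columns in }I\Bigr)=\prod_jE(F_j\mid z_{ji},\ i\in I).
\end{equation}
In particular, any $s-1$ rows are independent.
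\end{lemma}

\begin{proof}
Column $i$ is $Y_i$-measurable, so the first claim is our hypothesis applied to $(Y,C)$.

Fix a row $j$ and at most $s-2$ other rows. Let $C'$ be the distal closure in $Y$ of the factor generated by $C$ and those other $H_l$. By (F2), $(Y,C')$ extends $H_j$. The factor $C'^\flat$ contains $C^\flat$ and all entries of those other rows. So \eqref{eq:sated} shows that, given its own entries in the columns $I$, row $j$ is independent of those rows together with the columns $I$. This gives \eqref{eq:rows}.
\end{proof}

For regular $i$, let $P_i(\beta)$ be the operator on $L^2(X_{b_i})$ that conditions, under $\lambda_\beta$, first on the other variables and then on $z_i$. It is a positive self-adjoint contraction. Its fixed space is $L^2(W_i(\beta))$, where $W_i(\beta)$ consists of the events in $z_i$ that are determined by the other variables. For a cell of the array, write $P^r,W^r$ and $P^c,W^c$ for the analogous objects formed from its row and from its column.

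\begin{lemma}\label{lem:proj}
For every sated pair and regular $i$, almost surely $P_i(\beta)=E(\,\cdot\mid W_i(\beta))$. In each cell of a regular column, $P^r$ and $P^c$ commute.
\end{lemma}

\begin{proof}
Fix a regular column. Let $P$ act on functions of this column by conditioning on the other columns and then back on this one. By \eqref{eq:rows}, used twice,
\begin{equation}\label{eq:mult}
P\prod_jf_j=\prod_jP^rf_j
\end{equation}
for functions $f_j$ of at most $s-1$ different cells of the column. Thus the self-adjoint operator $P$ preserves the functions of one cell, and also the functions of the remaining cells. It commutes with the projections onto these two spaces, so $P^r$ commutes with $P^c$.

Let $\Lambda((f_j)_{j\in S})$ be the expectation of $\prod_jf_j$ in the column. By \eqref{eq:mult} and self-adjointness, applying $P^r$ to one argument of $\Lambda$ has the same effect as applying it to all the others. Let $j\ne l$, and let $f_*$ stand for the remaining arguments. Then
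\[
\Lambda(P^rf_j,f_l,f_*)=\Lambda(f_j,P^rf_l,P^rf_*)=\Lambda\bigl(P^rf_j,f_l,(P^r)^2f_*\bigr).
\]
Iterating, we may replace $f_*$ by $\Pi^rf_*$, where $\Pi^r=\lim_t(P^r)^t$. As $s\ge3$, another choice of $l$ lets us do the same to $f_l$. Moving $\Pi^r$ back to the $j$-th argument gives
\[
\Lambda(P^rf_j,f_l,f_*)=\Lambda(\Pi^rf_j,f_l,f_*).
\]
Hence $P^c(P^r-\Pi^r)=0$ in every cell of the column.

Apply this in the cell $(i,i)$. Put $D(\beta)=P_i(\beta)-E(\,\cdot\mid W_i(\beta))\ge0$. We obtain $D(\beta)D(\beta')=0$ for $\beta,\beta'$ independent and identically distributed over a point $b$. The average of $D$ over $b$ is therefore a positive operator with square zero. So $D=0$ almost surely.
\end{proof}

\subsection{Characters}

Let $U_b$ be the group of unimodular functions on $X_b$, modulo constants. A \emph{relation} at $\beta$ is a tuple $(\chi_1,\dots,\chi_m)$, with $\chi_i\in U_{b_i}$, such that $\prod_i\chi_i(z_i)$ is $\lambda_\beta$-almost surely a function of $z_0$ (a constant, if $0\notin S$). Relations form a group. Its $i$-th projection is denoted $\Xi_i(\beta)$, and the elements of $\Xi_i(\beta)$ are called \emph{characters}.

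In a relation, $\chi_i=\bar\chi_l\,w$ for $i\ne l$, with $w$ a function of the remaining $s-2$ variables. Conditioning on those variables gives $\int\chi_i=w\int\bar\chi_l$. If $\int\chi_i\ne0$, then $w$ is constant, and so are $\chi_i$ and $\chi_l$, by independence. It follows that $\Xi_i(\beta)$ is an orthonormal family. It also follows that $\chi_i\mapsto\chi_l$ defines a group isomorphism
\[
\vartheta_{il}(\beta):\Xi_i(\beta)\to\Xi_l(\beta).
\]
These objects are equivariant under $\Z^m$.

\begin{lemma}\label{lem:char}
Almost surely, the following hold in each cell $(j,i)$ with $i,j$ regular.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $L^2(W^r\cap W^c)$ has a basis of row characters.
\item If a column character $\chi$ is not orthogonal to $L^2(W^r)$, then it is a row character. Moreover, for regular $l\neq j$ and $q\neq i$, both sides of the following identity are defined:
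\begin{equation}\label{eq:flat}
\vartheta_{iq}(\beta'_l)\,\vartheta_{jl}(\beta_i)\,\chi=\vartheta_{jl}(\beta_q)\,\vartheta_{iq}(\beta'_j)\,\chi .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In regular columns put $V_{ji}=W^r\cap W^c$ for regular $j$, and $V_{0i}=W^r$. Note that Lemma \ref{lem:proj} applies to row $0$ as well, since $H_0$ is sated. By that lemma, if one variable of a line is partly determined by the others, only the $W$-parts of the regular ones are involved.

\emph{Step 1: for regular $j$, every $f\in L^2(V_{ji})$ is measurable with respect to the $V_{li}$, $l\ne j$.}
Indeed, $f$ equals a function $F$ of the rest of its column. This function is $W^c$-measurable in each regular variable. As $Pf=f$, formula \eqref{eq:mult} shows that $F$ is also $W^r$-measurable in each variable.

\emph{Step 2.} Let $q\ne i$ be regular, and put $y_j=(z_{jt})_{t\ne i,q}$. \emph{For every $j\in S$, every $f\in L^2(V_{ji})$ is measurable with respect to $V_{jq}$ and $y_j$.}
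We have $f=F(z_{jq},y_j)$, with $F$ being $W^r$-measurable in $z_{jq}$. This suffices if $j=0$. For regular $j$, Step 1 shows that $f$ is also a function of the cells outside row $j$ and column $i$. The columns other than $i$ are independent. Conditioning $F$ on those cells is therefore a tensor product of contractions, one for each column, and it preserves the norm of $F$. So $F$ is $W^c$-measurable in $z_{jq}$.

By Step 2 and symmetry, almost every value of $y_j$ gives an isomorphism of measure algebras $\tau_j(y_j):V_{ji}\to V_{jq}$. Each of the columns $i$ and $q$ is independent of $y=(y_j)_j$. Hence
\begin{equation}\label{eq:carry}
(\tau_j(y_j))_{j\in S}\text{ carries the joint law of }(V_{ji})_j\text{ to that of }(V_{jq})_j .
\end{equation}

\emph{Step 3.} Fix a regular $j$. Let $\mathcal G$ be the group of automorphisms $\sigma$ of $V_{ji}$ with the following property. For every $l\ne j$ there is an automorphism $\sigma_l$ of $V_{li}$ such that $(\sigma,\sigma_l)$, with the identity in the other rows, preserves the joint law of $(V_{ti})_t$.

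The group $\mathcal G$ is abelian. Indeed, extend two of its elements using two different rows $l$. Their commutator preserves the joint law and acts in row $j$ only, so it is trivial by Step 1.

Given $l\ne j$, let $y'$ be obtained from $y$ by resampling rows $j$ and $l$ conditionally on the others. Then $y_j$ and $y_j'$ are independent, because the rows other than $l$ are. By \eqref{eq:carry}, $\tau_j(y_j')^{-1}\tau_j(y_j)\in\mathcal G$ for almost every independent couple $(y_j,y_j')$.

Fix a typical $y_j'$, and for bounded $\phi$ put
\[
K_\phi=\int\phi(y_j)\,\tau_j(y_j')^{-1}\tau_j(y_j)\,dy_j .
\]
Since $z_{ji}$ and $z_{jq}$ are independent, $\tau_j(y_j')K_\phi$ has the bounded kernel $E(\phi\mid V_{ji}\vee V_{jq})$, and $K_1$ is the projection onto constants. The $K_\phi$ are thus compact, commute with $\mathcal G$, and have no common kernel. So $L^2(V_{ji})$ has a basis of eigenfunctions of $\mathcal G$. Invariant functions are constant, so the eigenfunctions may be taken unimodular.

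For an eigenfunction $\chi$, the function $\tau_j(y_j)\chi$ is a scalar multiple of $\chi^q:=\tau_j(y_j')\chi$. Thus $\chi(z_{ji})/\chi^q(z_{jq})$ is a function of $y_j$. This holds for every regular $q\ne i$, so $\chi/\prod_q\chi^q$ is a function of $z_{j0}$. Hence $\chi$ is a row character, which proves (a).

\emph{Step 4.} Write the column relation containing $\chi=\chi_j$ as $\prod_{l\in S}\chi_l=1$, where $\chi_0$ is a function of $z_{0i}$. Put $t_l=\|P^r\chi_l\|_2$. By \eqref{eq:mult}, $t_l=\prod_{l'\ne l}t_{l'}$ for all $l$. As $t_j\ne0$ and $s\ge3$, all $t_l$ equal $1$. So each $\chi_l$ is $V_{li}$-measurable.

For $\sigma\in\mathcal G$ we have $\sigma\chi_j/\chi_j=\chi_l/\sigma_l\chi_l$, and this is constant by independence. By Step 3, $\chi_j$ is a row character, and likewise so is every regular $\chi_l$. Finally, \eqref{eq:carry} maps the relation to a relation in column $q$. This is \eqref{eq:flat}.
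\end{proof}

Let $\Theta_b$ be the set of nontrivial $\chi\in U_b$ that, for some $i$, belong to $\Xi_i(\beta)$ with positive probability given $b_i=b$. It is countable, because $U_b$ is separable and each $\Xi_i(\beta)$ is orthonormal. By the Lusin--Novikov theorem, the bundle $\Theta$ is enumerated by measurable sections.

\begin{lemma}\label{lem:theta}
Almost surely, every nontrivial element of $\Xi_i(\beta)$ lies in $\Theta_{b_i}$. If $\Theta_b=\varnothing$ almost surely, then $\lambda_\beta$ is almost surely a product.
\end{lemma}

\begin{proof}
Work in the cell $(i,i)$, where $\beta,\beta'$ are independent and identically distributed over $b$. The kernel of the average of $P_i$ over $b$ is almost surely orthogonal to $L^2(W_i(\beta))$. So every nonzero $f\in L^2(W_i(\beta))$ has $P_i(\beta')f\ne0$ with positive probability in $\beta'$. Lemma \ref{lem:char}(b) now gives the first claim.

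If $\lambda_\beta$ is not a product, then $W_i(\beta)$ is nontrivial by Lemma \ref{lem:proj}. The projections commute, so $W_i(\beta)\cap W_i(\beta')$ is nontrivial with positive probability. Lemma \ref{lem:char}(a) then produces nontrivial characters.
\end{proof}

\subsection{A commutative ring}

We use the maps $\vartheta_{ij}$ to carry characters around closed loops.

Let $C\to B$ be any extension of standard systems. The pair $(X\times_BC,C)$ extends $(X,B)$. Put $\mathsf C=\sB\vee J_1C\vee\dots\vee J_mC$. A point of $\mathsf C$ consists of $\beta\in\sB$ and $c_1,\dots,c_m\in C$. By \eqref{eq:base}, the law of $\beta$ given $c_i$ is its law given $b_i$.

There are two kinds of \emph{moves} from a point $c\in C$. We may apply some $T_i^{\pm1}$, carrying characters along. Or, in a move of \emph{type} $(i,j)$ with $i\ne j$ regular, we choose a point of $\mathsf C$ conditionally on $c_i=c$, go to $c_j$, and carry characters by $\vartheta_{ij}(\beta)$ where it is defined. Since $\E$ is ergodic, $c_i$ and $c_j$ are relatively independent over $\cI(T_i)\cap\cI(T_j)$.

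A \emph{path} is a sequence of successive moves following a prescribed finite word in which every type occurs. The projections onto the algebras $\cI(T_i)\cap\cI(T_j)$ commute, so the endpoints of a path are independent within an ergodic component of $C$. A \emph{loop} consists of two paths with the same endpoints, conditionally independent given those endpoints, with the second traversed backwards. For given words, paths and loops form systems that extend $C$, and each of their moves has its original law.

Put $\Theta^{(1)}=\Theta$. Let $\Theta^{(2)}_b$ be the set of couples in $\Theta_b^2$ that lie in a common $\Xi_i(\beta)$ with positive probability. Moves almost surely preserve these bundles, since the $\Theta_b$ are countable. Pull the bundles back to $C$, with counting measure on the fibres. A measurable subset of either bundle is \emph{parallel} if it is almost surely preserved by every move, wherever the move is defined. As moves are reversible, the parallel sets form a $\sigma$-algebra.

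\begin{lemma}\label{lem:class}
Over almost every ergodic component of $C$ this $\sigma$-algebra is atomic; call its atoms \emph{classes}. Two points of a fibre are in the same class if and only if some loop carries one to the other with positive probability. Moreover, $C$ can be chosen so that no further extension of $C$ changes the partitions of the fibres into classes.
\end{lemma}

\begin{proof}
From a point $\omega$, each path leads to an absolutely continuous subprobability measure on the bundle over the component. Let $N(\omega)$ be the union of the sets where these densities are positive. It has positive measure: after a move of type $(i,j)$, a move of any type $(j,l)$ is defined with positive probability. It is parallel, since a move can be appended to any path. For almost every $\omega$, it lies in each member of a countable generating algebra of parallel sets that contains $\omega$. Hence $N(\omega)$ is the atom of $\omega$. Finally, $N(\omega)$ and $N(\omega')$ overlap exactly when a loop joins $\omega$ to $\omega'$ with positive probability.

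Extending $C$ can only refine the partitions of the fibres. For each of the countably many couples of enumerating sections, minimize the probability that they lie in one class. This is done by an inverse limit, as in Lemma \ref{lem:sated}.
\end{proof}

Replace $(X,B,\sB)$ by $(X\times_BC,C,\mathsf C)$ for such a $C$. The couplings $\lambda_\beta$ and all objects defined from them are pulled back. We now have the following property.
\begin{equation}\label{eq:stable}
\begin{minipage}{0.84\textwidth}
Over any extension of $B$, almost every fibre of a parallel set is a union of fibres of classes over $B$.
\end{minipage}
\end{equation}

Suppose that $\Theta$ is not almost surely empty. Restrict to the invariant set where it is nonempty, and choose measurably one class $O\subset\Theta$ over each ergodic component. Let $\Gamma_b\subset U_b$ be the group generated by $O_b$, written additively, and let $\chi(b)\in O_b$ be a section. Write $T^g_*:U_b\to U_{T^gb}$ for the push-forward.

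\begin{lemma}\label{lem:ring}
Almost every $\Gamma_b$ is an orthonormal family. Over almost every ergodic component of $B$ there are a countable commutative ring $R$ and a cocycle $h:\Z^m\times B\to R^\times$ such that:
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $\Gamma_b=R\chi(b)$ is a free $R$-module, and $T_*^g(r\chi(b))=h(g,b)\,r\,\chi(T^gb)$;
\item for independent $b,b'$ in the component, the laws of $h(g,b)/h(g,b')$, $g\in\Z^m$, form a tight family.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the system of finitely many independent paths and loops from a common point $b$. Each of them carries a subgroup of $U_b$ by an injective homomorphism. Call a composition of the maps given by loops a \emph{holonomy}. We claim that the following sets are parallel over $C$:
\begin{itemize}[nosep]
\item the domain of a path or of a holonomy;
\item the graph of a holonomy;
\item the set where two holonomies agree.
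\end{itemize}

To see this, build an extension $Y\to C$ as follows. Put a copy of the fibre of $X$ at each vertex. Identify copies joined by a move $T_i^{\pm1}$ through that transformation, and make the copies independent otherwise. The two ends of a move of type $(j,l)$ are then independent, just as $z_j$ and $z_l$ are under $\lambda_\beta$. So we can adjoin the other variables of $\lambda_\beta$, and each such move gives a copy of $Z_S$ in $Y$.

In $Y^\sharp$ each vertex has its own parameter $\beta'$. The parameter of the initial vertex, together with the $J_iC$, defines the moves over $C$. By \eqref{eq:flat} and equivariance, these moves commute with each step of each path, and they preserve the property that the step is defined. This proves the claim.

Now use \eqref{eq:stable}. A path or holonomy defined at one point of $O_b$ is defined on all of $\Gamma_b$. In particular, $\Gamma_b$ lies in some $\Xi_i(\beta)$ with positive probability, so it is orthonormal and $O_b^2\subset\Theta_b^{(2)}$. Also, two independent holonomies that agree at one point of $O_b$ agree on $\Gamma_b$. By Lemma \ref{lem:class}, for $\omega,\omega'\in O_b$ there is therefore exactly one automorphism of $\Gamma_b$ that sends $\omega$ to $\omega'$ and occurs as a holonomy with positive probability. These automorphisms form a group $A_b$, which acts simply transitively on $O_b$.

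Let $\kappa,\kappa'\in A_b$ and $\omega\in O_b$. The couples $(\omega,\kappa'\omega)$ and $(\kappa\omega,\kappa\kappa'\omega)$ are in the same class. The first lies on the graph of $\kappa'$, so by \eqref{eq:stable} the second does too. Thus $A_b$ is abelian.

It follows that the classes in $O\times_BO$ have as fibres exactly the graphs of the elements of $A_b$. This identifies the groups $A_b$ over a component with one countable set $A$, compatibly with all moves. The group law of $A_b$, and the kernel of its group ring acting on $\Gamma_b$, are invariant under $\Z^m$ and hence constant. Let $R$ be the quotient of $\Z[A]$ by this kernel. Then (a) holds, with $h$ taking values in $A$.

Let $\pi$ be a path from $b$ to $b'$ that is defined on $O_b$; this is an invariant condition on $\pi$. The path commutes with $A$ and sends $\chi(b)$ to $\kappa(\pi)\chi(b')$ for some $\kappa(\pi)\in A$. Equivariance gives
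\[
h(g,b)/h(g,b')=\kappa(\pi)/\kappa(T^g\pi).
\]
The right side is tight, uniformly in $g$. Summing over all words with summable positive weights, the endpoints of these paths have a law equivalent to the product measure, because $N(\chi(b))=O$. This gives (b).
\end{proof}

\subsection{Finite quotients}\label{sec:finite}

\begin{lemma}\label{lem:finite}
Let $\eta_1,\dots,\eta_m$ be unimodular functions on $X$ that represent sections of $\Gamma$, one of which, $\eta_l$, is nowhere trivial. Let $|f_0|\le1$ and let $\alpha:X\to\T^p$ be measurable. Then the following function is negligible:
\[
w(a,d)=\Bigl\|E\Bigl(f_0\,e(d\cdot\alpha)\prod_iT_i^{a_i}\eta_i\Bigm|B\Bigr)\Bigr\|_2^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:negl}(b) we may work over one ergodic component. Fix $0<\varepsilon<1/3$. By Lemma \ref{lem:ring}(b) there are a finite set $F\subset R^\times$ and elements $h_i(t)\in R^\times$ such that, for all $i$ and $t\in\Z$,
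\begin{equation}\label{eq:quasi}
h(te_i,b)\in h_i(t)F\quad\text{with probability greater than }1-\varepsilon .
\end{equation}
By the cocycle identity, $h_i(t+t')/(h_i(t)h_i(t'))$ lies in the finite set $FFF^{-1}$. So the $h_i$ are quasi-homomorphisms from $\Z$ to a finitely generated group $A_0\subset R^\times$. After enlarging $F$, we may take
\[
h_i(t)=\prod_j\zeta_j^{\lfloor t\theta_{ij}\rfloor},
\]
where the $\zeta_j$ are a basis for a free part of $A_0$, and $\theta_{ij}\in\R$.

Write $\eta_i=r_i(b)\chi(b)$. On the fibre over $b$, the function $T_i^{a_i}\eta_i$ represents $h(a_ie_i,b)^{-1}r_i(T_i^{a_i}b)\chi(b)$. Put $\Phi_d=\bar f_0e(-d\cdot\alpha)$. By \eqref{eq:quasi}, $w$ is at most $2m\varepsilon$ plus a finite sum of integrals over $b$ of functions
\[
w_b(a,d)=\bigl|\langle\Phi_d,G(a)\chi(b)\rangle_{L^2(X_b)}\bigr|^2,\qquad G(a)=\sum_ih_i(a_i)^{-1}r_i .
\]
Here the $r_i\in R$ are constants and $r_l\ne0$. By Lemma \ref{lem:negl}(b), it is enough to show that each $w_b$ is negligible.

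The elements $h_l(t)r_l$ take infinitely many values. Otherwise \eqref{eq:quasi} would give a finite set of nonzero $r\in R$ with
\[
\sum_r\bigl\|E\bigl(T_l^t(r\chi)\,\overline{r_l\chi}\bigm|B\bigr)\bigr\|_2^2\ge1-\varepsilon\qquad\text{for all }t,
\]
contrary to weak mixing. Hence $h_l(t)$ grows linearly in the quotient of $A_0$ by the stabilizer of $r_l$. Given $K$, we can therefore choose $L$ so that none of the finitely many elements
\[
\zeta=h_l(t+jL)/h_l(t),\qquad t\in\Z,\ 1\le j\le K,
\]
fixes $r_l$.

Let $R_0$ be the subring generated by $A_0$ and the $r_i$. Finitely generated commutative rings are residually finite. So $R_0$ has an ideal $\mathfrak a$ of finite index that contains none of the elements $(\zeta-1)r_l$. For a coset $q\in R_0/\mathfrak a$, the set $\{a:G(a)\in q\}$ contains at most one of the points $a+jLe_l$, $0\le j\le K$, for each $a$. Its density is thus at most $1/K$. Membership in it is determined by the residues of the $\lfloor a_i\theta_{ij}\rfloor$ modulo a fixed integer. Its indicator is therefore a Riemann integrable function of a rotation, and is bounded above by a trigonometric polynomial $\varphi_q(a)$ of mean at most $2/K$. Consequently,
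\[
w_b(a,d)\le\sum_q\varphi_q(a)\psi_q(d),\qquad\text{where }\psi_q(d)=\sum_{r\in q}|\langle\Phi_d,r\chi(b)\rangle|^2 .
\]

We check that $\psi_q\in\cF$. The circle is divisible, so we can choose representatives of the $r\chi(b)$, $r\in R_0$, multiplicatively. They are orthonormal, so they define a map $X_b\to\widehat{R_0}$ onto Haar measure. Let $F_d$ be the conditional expectation of $\Phi_d$ under this map. For almost every $y\in\widehat{R_0}$, the function $d\mapsto F_d(y)$ is the transform of a measure of norm at most $1$. By Parseval's identity,
\[
\psi_q(d)=\frac1{|\mathfrak a^\perp|}\sum_{v\in\mathfrak a^\perp}\overline{v(q)}\int F_d(y+v)\overline{F_d(y)}\,dy .
\]
So $\psi_q\in\cF$. Since $\sum_q\psi_q\le1$, our majorant for $w_b$ belongs to $\cF$ and has mean at most $2/K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Suppose that $\lambda_\beta$ is not almost surely a product. By Lemma \ref{lem:theta}, $\Theta$ is nonempty on a set of positive measure, so we can choose $O$ as above. Let $X'$ be the factor generated by $B$ and the sections of $\Gamma$. By Lemmas \ref{lem:finite} and \ref{lem:negl}(a), equation \eqref{eq:indep} holds whenever the $f_i$, $i\ge1$, are $X'$-measurable. By (F2), the factors $J_1X',\dots,J_mX'$ and $X_0$ are then independent over $B^\flat$. But with positive probability there is a relation at $\beta$ whose members all lie in $O$. In such a relation, the nonconstant function $\chi_1(z_1)$ is determined by the other members and $z_0$. This is a contradiction.
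\end{proof}

\subsection{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

\begin{proposition}\label{prop:mean}
Let $\E$ be an ergodic mean on $\Z^m\times\Z^p$, let $X$ be a system, and let $\alpha:X\to\T^p$ be measurable. If $f_0,\dots,f_m$ are bounded and $E(f_i\mid\cI(T_i))=0$ for some $i\ge1$, then
\[
\E_{(a,d)}\int f_0\,e(d\cdot\alpha)\prod_{i=1}^mT_i^{a_i}f_i\,d\mu=0 .
\]
\end{proposition}

\begin{proof}
We may assume that $X$ is standard. We use induction on $m$, for all $p$ at once; the case $m=0$ is vacuous. Call a factor $B$ \emph{good} if the assertion holds whenever $f_1,\dots,f_m$ are $B$-measurable, with $f_0$ and $\alpha$ arbitrary. The trivial factor is good, and so is an increasing join of good factors. By Proposition \ref{prop:mix}, $X$ is good if the distal closure of the trivial factor is. So it is enough to show that a $T_l$-compact extension $B'$ of a good factor $B$ is good.

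Let $\cR(B)\subset X^\sharp$ be generated by $X$, all the families $(e(d\cdot\alpha))_n$, and the $J_iB$ with $i\ne l$. We claim that
\begin{equation}\label{eq:claim}
J_lf\perp L^2(\cR(B'))\qquad\text{for }f\in L^\infty(B')\text{ with }E(f\mid\cI(T_l))=0 .
\end{equation}
Given this, we can replace $f_l$ by $E(f_l\mid\cI(T_l))$, absorb it into $f_0$, and apply the induction hypothesis. So \eqref{eq:claim} finishes the proof.

Suppose first that $T_lf=e(\theta)f$ as in (F3). Then $\theta\ne0$ on the support of $f$, and $T_l^{a_l}f=e(a_l\theta)f$ is one more twist. By the induction hypothesis, with $p+1$ in place of $p$, the other $f_i$ may be replaced by their invariant parts. What remains has the form $\E\int f_0f\,e(a_l\theta+d\cdot\alpha)\,d\mu$, which is zero. By (F3) we may now assume that $f\perp\cZ(T_l)$.

Suppose next that $f$ is $B$-measurable. As $B$ is good,
\[
E\bigl(J_l(T_l^hf\cdot\bar f)\bigm|\cR(B)\bigr)=E\bigl(T_l^hf\cdot\bar f\bigm|\cI(T_l)\bigr),
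\]
and this tends to zero in density. The extension $\cR(B')\to\cR(B)$ is $T_l$-compact, so (F1) gives \eqref{eq:claim} for such $f$. It follows that $E(F\mid J_lB)$ is $T_l$-invariant for every $F\in L^2(\cR(B'))$.

Finally, let $f\in L^\infty(B')$ and $F\in L^\infty(\cR(B'))$. The projection of $F$ onto $\cZ(T_l)$ is orthogonal to $J_lf$, so assume that $F\perp\cZ(T_l)$. By the invariance just proved,
\[
\|E(T_l^hF\cdot\bar F\mid J_lB)\|_2\le\|E(T_l^hF\cdot\bar F\mid\cI(T_l))\|_2,
\]
and this tends to zero in density. By (F1), $F$ is orthogonal to the compact extension $J_lB'$ of $J_lB$. This proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By multilinearity, it suffices to show that $|c|$ is negligible when some $f_l$, $l\ge1$, is orthogonal to all eigenfunctions of $T_l$. In that case $f_l\otimes\bar f_l$ is orthogonal to the $(T_l\times T_l)$-invariant functions. Proposition \ref{prop:mean}, applied on $X\times X$ with $p=0$, gives $\E|c|^2=0$ for every ergodic mean. Hence $\E|c|=0$, and Lemma \ref{lem:negl}(a) applies. For the last assertion, approximate $c_{\rm ap}$ uniformly by a trigonometric polynomial.
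\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $E(f_l\mid\cI(T_l))=0$ for some $l$. The squared norm of the average is $\int c\,d(\nu_N\times\nu_N)$, where $c$ is a correlation of the $2k$ transformations $T_1,\dots,T_k,T_1,\dots,T_k$. The measures $\nu_N\times\nu_N$ are Weyl-equidistributed. By Theorem \ref{thm:A} and Lemma \ref{lem:negl}(c), the limit is $M(c_{\rm ap})=0$.
\end{proof}

We shall use Chu's inequality \cite[Lemma 1.6]{Chu}: for all $\sigma$-algebras $\mathcal X_1,\dots,\mathcal X_k$,
\begin{equation}\label{eq:chu}
\int1_A\prod_{i=1}^kE(1_A\mid\mathcal X_i)\,d\mu\ge\mu(A)^{k+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The correspondence principle gives (iii)$\Rightarrow$(ii). Basic Bohr sets have positive density, so (ii)$\Rightarrow$(i).

Assume (i), and take $f_0=\dots=f_k=1_A$. By \eqref{eq:chu}, $c_{\rm ap}(0)\ge\mu(A)^{k+1}$. By almost periodicity there is a basic Bohr set $E$ such that $c_{\rm ap}>\mu(A)^{k+1}-\varepsilon/2$ on $(E-E)^k$. By (i), $u(n)\in(E-E)^k$ for a set of $n$ of positive upper density. By Theorem \ref{thm:A} and Lemma \ref{lem:negl}(c), $|c-c_{\rm ap}|(u(n))<\varepsilon/2$ outside a set of density zero. This gives (iii).
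\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:round}]
Write $f=(f_1,\dots,f_k)$ and $u=(\rho\circ f_i)_i$. Choose a Schwartz function $K\ge0$ on $\R^k$ that is at least $1$ at all the points $f(n)-u(n)$, with $\widehat K$ supported in the neighborhood of $0$ given by the hypothesis. For almost periodic $\varphi$ put $\widetilde\varphi(x)=\sum_a\varphi(a)K(x-a)$. Then
\[
\frac1N\sum_{n\le N}\widetilde\varphi(f(n))\longrightarrow M(\varphi)\int K .
\]
This follows from Poisson summation when $\varphi$ is a character, and in general by uniform approximation. If $\varphi\ge0$, then $\varphi(u(n))\le\widetilde\varphi(f(n))$. So $u$ is Bohr-diffuse.
\end{proof}

\section{Examples}

\begin{proof}[Proof of Example \ref{ex:1}]
Let $g=(g_1,g_2)$ and $s\in\R^2$. We have
\[
s\cdot g(n)=(s_1+\lambda s_2)n^{3/2}+s_2Q(n+\xi).
\]
So the averages of $e(s\cdot g(n))$ tend to zero unless $s\in\Z\cdot(-\lambda/Q,1/Q)$. Corollary \ref{cor:round} applies, and it remains to check (i).

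If $Q\|\xi\|_\T<(1+|\lambda|)/2$, there is $x\in(-\frac12,\frac12)^2$ with $(x_2-\lambda x_1)/Q\equiv\xi\pmod1$. For each $s$, the sequence $e(s\cdot(g(n)-x))$ either has mean zero or is identically $1$. Given $\theta_1,\dots,\theta_r$ and $\theta_0=1$, the points $(\theta_j(g_i(n)-x_i))_{i,j}$ are therefore equidistributed in a closed subgroup of a torus. For every $\delta>0$, they lie within $\delta$ of $0$ for a set of $n$ of positive density. If $\delta$ is small, then for these $n$ we have $|[g_i(n)]-(g_i(n)-x_i)|\le\delta$. Hence $\|\theta_j[g_i(n)]\|_\T\le(1+|\theta_j|)\delta$.

If $E$ is a basic Bohr set with frequencies $\theta_j$ and radius $\varepsilon$, then $E-E$ contains every integer $a$ with $\|a\theta_j\|_\T<\varepsilon/2$ for all $j$. This gives (i).
\end{proof}

For the second example we use Vinogradov's estimate \cite[Lemma 6.12]{Tit}; exponential sums of this type were treated by Karatsuba \cite{Kar}. There are absolute constants $c,C>0$ with the following property. Suppose that $j\ge8$, that $\lambda\le|g^{(j)}|/j!\le2\lambda$ on an interval of length $Q\ge2$, and that $\lambda^{-1/3}\le Q\le\lambda^{-1}$. Then the sum over that interval satisfies
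\begin{equation}\label{eq:vin}
\Bigl|\sum_ne(g(n))\Bigr|\le Ce^{Cj\log^2j}\,Q^{1-c/(j^2\log j)}\log Q .
\end{equation}

\begin{proof}[Proof of Example \ref{ex:2}]
Put $L=\log N$ and $D_i(z)=\gamma_iz^{\gamma_i-1}$. The set of $L$ with $\|D_i(L)\|_\T<\eta$ has density $O(\eta)$. So for some fixed $\eta>0$ there are arbitrarily large $N$ with $\|D_i(L)\|_\T\ge\eta$ for all $i$. We use only these $N$. Let $\nu_N$ be the distribution of $([f_i(n+h)])_{i\le k,\,0\le h\le\ell}$ for $N<n\le2N$.

By Theorem \ref{thm:B}, \eqref{eq:chu} and the correspondence principle, it suffices to show that $(\nu_N)$ is Weyl-equidistributed. Approximating the periodic functions $e(t([x]-x))$ by trigonometric polynomials reduces this to
\begin{equation}\label{eq:weyl}
\sum_{N<n\le2N}e(g(n))=o(N)
\end{equation}
for each nontrivial real combination $g(t)=\sum_{i,h}c_{ih}f_i(t+h)$.

We first estimate derivatives. Let $J=10\max_iL^{\gamma_i-1}$, and fix $f=f_i$ and $D=D_i$. The functions $q_j(z)=t^jf^{(j)}(t)/f(t)$, where $t=e^z$, satisfy
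\[
q_{j+1}/q_j=D-j+q_j'/q_j .
\]
We claim that for $j\le J$,
\[
|q_{j+1}/q_j-(D(L)-j)|\le\eta/2\qquad\text{on the disc }|z-L|\le L^{2/3}\bigl(1-\tfrac j{2J}\bigr).
\]
On these discs $D(z)-D(L)=o(1)$, since $\gamma_i<4/3$. If the claim holds below $j$, then $\log\bigl(q_j/\prod_{j'<j}(D(L)-j')\bigr)=O(J)$ on the preceding disc. Cauchy's estimate gives $q_j'/q_j=O(J^2L^{-2/3})=o(1)$ on the current one, which proves the claim. Hence, uniformly for $j\le J$ and $N\le t\le3N$,
\[
|f_i^{(j)}(t)|=N^{L^{\gamma_i-1}-j+o(1)},\qquad f_i^{(j+1)}(t)/f_i^{(j)}(t)=O(J/N).
\]

Let $f_i$ be the fastest-growing function that occurs in $g$, and let $r\ge0$ be least with $\sum_hc_{ih}h^r\ne0$. By Taylor's formula, $g^{(j)}=(c'+o(1))f_i^{(j+r)}$ for a constant $c'\ne0$, uniformly for $j+r<J$. We can thus choose $j=L^{\gamma_i-1}+O(1)$ with
\[
N^{-5/2}\le|g^{(j)}|/j!\le N^{-1}\qquad\text{on }[N,2N].
\]
On intervals of length $Q=\lfloor N^{9/10}\rfloor$, the function $g^{(j)}$ varies by a factor $1+o(1)$, so \eqref{eq:vin} applies. Its right side is $o(Q)$, because $j^3\log^3j=o(L)$. This proves \eqref{eq:weyl}.
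\end{proof}

\end{document}
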